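\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathtools,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}

\title[Multiplier thresholds in higher step]{Norm growth of imaginary powers of sub-Laplacians and multiplier thresholds in higher step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a sub-Laplacian $L$ on a stratified group of dimension $d$ and homogeneous dimension $Q$, the sharp order of smoothness $\varsigma(L)$ in the Mihlin--H\"ormander theorem lies between $d/2$ and $Q/2$. In high step these bounds have different orders of magnitude, and we prove that both orders occur: $\varsigma(L)=d/2$ on the model filiform groups, while $\varsigma(L)=d^2/8+O(d)=Q/4+O(d)$ on the other stratified filiform groups. On the five-dimensional Cartan group we prove that $\varsigma(L)=3$ and that $\lVert L^{it}\rVert_{L^p\to L^p}\gtrsim\langle t\rangle^{6\lvert\frac12-\frac1p\rvert}$, with the optimal exponent. The lower bounds adapt A. Bulj's stationary phase argument for homogeneous unimodular Fourier multipliers.
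\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a stratified group with Lie algebra $\mathfrak g=\bigoplus_j\mathfrak g_j$, dimension $d$ and homogeneous dimension $Q=\sum_jj\dim\mathfrak g_j$. A basis $(X_j)$ of $\mathfrak g_1$, viewed as a system of left-invariant vector fields, defines the sub-Laplacian $L=-\sum_jX_j^2$. Fix a nonzero real $\chi\in C_c^\infty((0,\infty))$ and, for a bounded Borel function $F$, put
\[\norm{F}_{q,s}:=\sup\abs F+\sup_{r>0}\norm{\chi F(r\,\cdot)}_{L^q_s(\R)},\]
where $L^q_s$ is the Sobolev space of order $s$. Following \cite{MM16}, let $\varsigma(L)$ be the infimum of those $s$ for which
\[\norm{F(L)}_{L^1\to L^{1,\infty}}\lesssim\norm{F}_{2,s},\]
and let $\varsigma_-(L)$ be the infimum of those $s$ for which $\norm{F(L)}_{L^p\to L^p}\lesssim_p\norm F_{\infty,s}$ for all $p\in(1,\infty)$. The upper bound below is due to Christ and to Mauceri and Meda, and the lower bound to Martini, M\"uller and Nicolussi Golo.

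\begin{theorem}[\cite{Ch91,MaMe90,MMN23}]\label{thm:known}
On every stratified group, $d/2\le\varsigma_-(L)\le\varsigma(L)\le Q/2$.
\end{theorem}

M\"uller and Stein \cite{MS94} and Hebisch \cite{He93} discovered that $\varsigma(L)=d/2$ on Heisenberg groups. The same equality is known for many groups of step two, including all those with $d\le7$ \cite{MM14}. Determining the threshold in general, and in particular deciding whether it is always $d/2$, is a long-standing problem; see \cite[\S1.1]{MM24} and \cite{Ni25}.

In step two one has $Q<2d$, so Theorem \ref{thm:known} determines the threshold up to a factor of two. In higher step $Q$ can be as large as $(d^2-d+2)/2$, and even the order of magnitude of the threshold was unknown. Improvements of the bound $Q/2$ on particular groups were found in \cite{HZ95,Ma12}. To our knowledge, the only group of step greater than two with a known threshold is the four-dimensional Engel group, where Han and Yang \cite{HY26} recently proved that it equals $d/2$.

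We determine the threshold asymptotically on the groups for which $Q$ is largest. These are the filiform groups, which have step $d-1$. By Vergne's classification \cite{Ve70} they form two families, where we list only the nonzero brackets.
\begin{itemize}
\item The model group $\MM_d$, $d\ge3$, has a Lie algebra with basis $X,Y_0,\dots,Y_{d-2}$ and $[X,Y_j]=Y_{j+1}$ for $j<d-2$.
\item The group $\VV_d$, $d=2n+2$, has a Lie algebra with basis $X,Y_0,\dots,Y_{2n-1},Z$, with $[X,Y_j]=Y_{j+1}$ for $j<2n-1$ and $[Y_j,Y_{2n-1-j}]=(-1)^{n+j}Z$.
\end{itemize}
In both cases $L=-X^2-Y_0^2$. The groups $\MM_4$ and $\VV_4$ are both isomorphic to the Engel group. We also consider the Cartan group, the free nilpotent group of step three on two generators, for which $d=5$ and $Q=10$.

\begin{theorem}\label{thm:intro}
\begin{enumerate}[(a)]
\item On $\VV_d$, for every even $d\ge6$,
\[\frac{d^2}8-\frac d2+\frac32\le\varsigma_-(L)\le\varsigma(L)\le\frac{d^2}8+\frac d2-\frac12.\]
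\item On $\MM_d$, for every $d\ge3$, we have $\varsigma_-(L)=\varsigma(L)=d/2$.
\item On the Cartan group, $\varsigma_-(L)=\varsigma(L)=3$.
\end{enumerate}
\end{theorem}

By part (a), there is no constant $C$ for which smoothness of order $Cd$ suffices on all stratified groups, and the largest threshold in even dimension $d$ is comparable to $d^2$. Part (b) extends the threshold of \cite{HY26} to every step. Since the layers of $\MM_d$ and $\VV_d$ have the same dimensions, these dimensions do not determine even the order of the threshold. Part (c) shows that five is the least dimension in which $d/2$ fails, because a stratified group of smaller dimension has step at most two or is the Engel group.

The lower bounds in (a) and (c) follow from a statement about a single family of multipliers, valid for every $p$.

\begin{theorem}\label{thm:main}
Let $G$ be $\VV_{2n+2}$ and $D=n^2+2$, or let $G$ be the Cartan group and $D=6$. Let $\varphi\in C^\infty((0,\infty),\R)$ satisfy $\varphi'>0$ and $\varphi''\le0$. Then, for $p\in[1,\infty]$ and $t\in\R$,
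\[\norm{e^{it\varphi(L)}\chi(L)}_{L^p\to L^p}\gtrsim_{G,p,\varphi,\chi}\jap t^{D\abs{\frac12-\frac1p}}.\]
\end{theorem}

The choice $\varphi=\log$ gives the same lower bound for the imaginary powers $L^{it}$, while $\varphi(\lambda)=\sqrt\lambda$ gives the half-wave propagator. On the Cartan group the exponent is optimal for every $p$, by the $L^1$ bound \eqref{eq:L1} below and interpolation with $L^2$. In particular, the sharp loss of derivatives for the wave equation there is $6\abs{\frac12-\frac1p}$, up to the endpoint, in contrast to the loss $(d-1)\abs{\frac12-\frac1p}$ on M\'etivier groups \cite{MM24}.

\subsection{Notation}
We write $\jap t=(1+t^2)^{1/2}$, and $A\lesssim B$ if $A\le CB$ with $C$ independent of the varying parameters. The Fourier transform is normalized by $f(x)=\int\widehat f(\xi)e^{i\xi\cdot x}d\xi$. On a group, $\nabla=(X_j)_j$ is the horizontal gradient, and the kernel $K$ of $F(L)$ is defined by $F(L)f=f*K$. It satisfies $K(g^{-1})=K(g)$, since $L$ is real and symmetric. For $x,e\in\R^2$ we put $x\wedge e=x_1e_2-x_2e_1$ and $e^\perp=(-e_2,e_1)$.

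\section{Idea of the proof and preliminaries}

For a $0$-homogeneous phase $\Phi$ on $\R^d$, Bulj \cite{Bu23} bounds the multiplier $e^{it\Phi}$ from below by applying it to one fixed function with localized Fourier transform. A change of variables adapted to the homogeneity produces nondegenerate stationary points near a nondegenerate extremum of $\Phi$. Stationary phase then gives the height of the image on a large set, and Fatou's lemma gives a base times height bound.

We follow the same plan. The generic representations of $\VV_{2n+2}$ depend on two parameters, and an eigenvalue of $L$ is a homogeneous function of them. Near a minimum of its profile, homogeneity provides a nondegenerate Hessian. The resulting wave travels a distance comparable to $t$ in the direction $X$. What is new is that the group law shears it on the way: the singular values of $e^{t\ad X}$ that grow with $t$ are comparable to $t,t^3,\dots,t^{2n-1}$. The base therefore has measure $t^{n^2+2}$. On the Cartan group the direction of travel varies too, which enlarges the base from $t^3$ to $t^6$. Stationary phase was used for lower bounds on groups in \cite{MS94,MM16,MMN23}. For $n=1$ our eigenvalue problem is Montgomery's \cite{Mo95}, and related travelling waves appear in \cite{CL22}.

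For the upper bounds we cut the kernel into frequency pieces and find barriers that a piece cannot cross. The classical energy argument for finite propagation speed then confines it to a small set, on which we use the Cauchy--Schwarz inequality. The barriers come from comparing left- and right-invariant vector fields, a device that goes back to \cite{He93,HZ95}.

\subsection{Preliminaries}
We use the following known results.
\begin{enumerate}[(P1)]
\item The map taking $F$ to the kernel of $F(L)$ is continuous from $\Sch(\R)$ to $\Sch(G)$ \cite{Hu84}. Every left-invariant differential operator $P$ satisfies $\norm{Pf}_2\lesssim\norm{(1+L)^Nf}_2$ for some $N$ \cite{Fo75}.
\item For a unitary representation $\pi$, the operator $d\pi(L)$ is essentially self-adjoint on smooth vectors, and $e^{-d\pi(L)}=\pi(h)$, where $h$ is the kernel of $e^{-L}$ \cite[Chapter 4]{FR16}.
\item A self-adjoint holomorphic family of type (A) with compact resolvent, defined near $\R$, has eigenvalues and normalized eigenvectors that are real-analytic on $\R$ \cite[Theorem VII.3.9]{Ka76}.
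\item If $s>1/2$ and the kernel of $F(L)$ has $L^1$ norm $\lesssim_I\norm F_{L^2_s}$ whenever $F$ is supported in a compact set $I\subset(0,\infty)$, then $\varsigma(L)\le s$ \cite[Theorem 4.6]{Ma12}.
\item Let $\kappa\in C_c^\infty(\R^2)$ and let $\Psi$ be smooth and real, with exactly one critical point $\xi$ in $\supp\kappa$, which is nondegenerate. If $A_t\to A$ in $C^\infty$ near $\supp\kappa$, then \cite[Theorems 7.7.1 and 7.7.5]{Ho90}
\[\lim_{t\to\infty}t\,\abs[\Big]{\int e^{it\Psi}\kappa A_t}=2\pi\abs{\det\Psi''(\xi)}^{-1/2}\abs{\kappa(\xi)A(\xi)}.\]
\end{enumerate}
We also need the Gaussian formula: for $B$ positive definite and $A\in\Sch(\R^n)$,
\begin{equation}\label{eq:gauss}
\int e^{\frac i2\jap{Bx,x}}A(x)\,dx=\frac{(2\pi i)^{n/2}}{(\det B)^{1/2}}\int e^{-\frac i2\jap{B^{-1}\xi,\xi}}\widehat A(\xi)\,d\xi.
\end{equation}

We realize the Cartan group on $\R^2_x\times\R_z\times\R^2_w$, with Lebesgue measure and the left-invariant fields
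\[X_e=e\cdot\nabla_x+(x\wedge e)\big(\tfrac12\partial_z+\tfrac13x\cdot\nabla_w\big),\qquad e\in\R^2.\]
For every unit vector $e$ we have $L=-X_e^2-X_{e^\perp}^2$ and $[X_e,X_{e^\perp}]=\partial_z+x\cdot\nabla_w$. The fields
\[\widetilde X_e=e\cdot\nabla_x-(x\wedge e)\big(\tfrac12\partial_z+\tfrac16x\cdot\nabla_w\big)+z\,e\cdot\nabla_w\]
commute with all the $X_{e'}$, so they are right-invariant. For the same reason, Euclidean translations in $(z,w)$ are left translations.

\section{Proofs}

Let $n\ge1$. For $\zeta>0$ and $\tau\in\R$, the group $\VV_{2n+2}$ has a unitary representation $\pi=\pi_{\zeta,\tau}$ on $L^2(\R^n)$, with variables $x_0,\dots,x_{n-1}$, given by $d\pi(Z)=i\zeta$ and
\begin{gather*}
d\pi(Y_j)=\partial_j,\qquad d\pi(Y_{2n-1-j})=i(-1)^{n+j}\zeta x_j\qquad(0\le j<n),\\
d\pi(X)=i\tau+\frac i2\zeta x_{n-1}^2-\sum_{j=0}^{n-2}x_j\partial_{j+1}.
\end{gather*}
Its smooth vectors are the Schwartz functions. When $n=1$, we have $d\pi(L)=-\partial_x^2+(\tau+\zeta x^2/2)^2$. Our first lemma provides the homogeneous phase.

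\begin{lemma}\label{lem:eigen}
There are a positive real-analytic function $\mu$ on $\R$, tending to $\infty$ at $\pm\infty$, and a smooth map $(\zeta,\tau)\mapsto\psi_{\zeta,\tau}\in\Sch(\R^n)\setminus\{0\}$ such that
\[d\pi_{\zeta,\tau}(L)\psi_{\zeta,\tau}=\lambda(\zeta,\tau)\psi_{\zeta,\tau},\qquad\lambda(\rho^{2n+1},\rho\sigma)=\rho^2\mu(\sigma).\]
\end{lemma}

\begin{proof}
Write $\pi_\sigma=\pi_{1,\sigma}$ and $H_\sigma=d\pi_\sigma(L)$. For $P$ in the enveloping algebra we have $d\pi_\sigma(P)\pi_\sigma(h)=\pi_\sigma(h_P)$, with $h_P\in\Sch(G)$ independent of $\sigma$. This operator is smooth in $\sigma$ in the operator norm, since $\pi_\sigma$ is $\pi_0$ times the character that sends $\exp(aX)$ to $e^{i\sigma a}$. Polynomials in the $Y_j$ give all differential operators with polynomial coefficients. Hence $e^{-H_\sigma}=\pi_\sigma(h)$ maps $L^2$ to $\Sch(\R^n)$, smoothly in $\sigma$, and in particular it is compact.

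We have $H_\sigma=H_0-2i\sigma\,d\pi_0(X)+\sigma^2$ and $\norm{d\pi_0(X)\psi}_2^2\le\jap{H_0\psi,\psi}$, so this family is of type (A). By (P3) there is an analytic eigenpair $\mu(\sigma),\psi_\sigma$. The identity $\psi_\sigma=e^{\mu(\sigma)}\pi_\sigma(h)\psi_\sigma$ shows that $\psi_\sigma$ is smooth with values in $\Sch(\R^n)$. If $\mu(\sigma)=0$, then $X$ and $Y_0$ would annihilate $\psi_\sigma$, and so would $Z$, which is impossible.

There is a fixed polynomial $P$ in the $Y_j$ with $d\pi_\sigma(X-P)=i\sigma$. Thus $\abs\sigma e^{-\mu(\sigma)}\le\norm{h_{X-P}}_1$, and $\mu(\sigma)\to\infty$ as $\abs\sigma\to\infty$. Finally, set $\psi_{\rho^{2n+1},\rho\sigma}(x)=\psi_\sigma(\rho x_0,\rho^2x_1,\dots,\rho^nx_{n-1})$.
\end{proof}

The next lemma plays the role of the main lemma of \cite{Bu23}.

\begin{lemma}\label{lem:phase}
Let $\varphi$ be as in Theorem \ref{thm:main} and $\Phi=\varphi\circ\lambda$. There are $\kappa\in C_c^\infty((0,\infty)\times\R)$ and a nonempty open set $\mathcal O\subset\R\times(0,\infty)$ such that, for $(u,v)\in\mathcal O$, the function $\Phi(\zeta,\tau)+\zeta u+\tau v$ has exactly one critical point $\xi(u,v)$ in $\supp\kappa$. This point is nondegenerate, and $\kappa\cdot(\chi\circ\lambda)$ does not vanish at it.
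\end{lemma}

\begin{proof}
Put $k=2n+1$. In the coordinates $(\zeta,\tau)=(\rho^k,\rho\sigma)$,
\[k\,\partial_\zeta\Phi=\varphi'(\lambda)\rho^{2-k}(2\mu-\sigma\mu'),\qquad\partial_\tau\Phi=\varphi'(\lambda)\rho\mu'.\]
Let $\mu$ attain its minimum at $\sigma_0$, and fix $\rho$ with $\chi(\rho^2\mu(\sigma_0))\ne0$. Since $\mu$ is analytic and nonconstant, as $\sigma\uparrow\sigma_0$ we have $\mu'<0$, $\mu''\ne0$ and $\mu'=o(\mu'')$. Hence
\[\det\frac{\partial(k\,\partial_\zeta\Phi,\partial_\tau\Phi)}{\partial(\rho,\sigma)}=\mu''\Big(2\mu\rho^{2-k}\varphi'(\lambda)\big(2\lambda\varphi''(\lambda)-(k-2)\varphi'(\lambda)\big)+o(1)\Big).\]
The large bracket has a negative limit. So there is a point at which $\Phi''$ is invertible, $\partial_\tau\Phi<0$ and $\chi\circ\lambda\ne0$. Take a neighbourhood on which these properties persist and $\nabla\Phi$ is injective. Let $\kappa\not\equiv0$ be supported there and put $\mathcal O=-\nabla\Phi(\{\kappa\ne0\})$.
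\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By conjugation and duality, the norm is unchanged when $t$ is replaced by $-t$ or $p$ by $p'$. By interpolation it is therefore at least the $L^2$ norm, which is $\sup\abs\chi$. It suffices to treat $p\le2$ and $t\to+\infty$.

We construct a fixed $f\in\Sch(G)$ and, for each $t$, an injective map $g_t$ from a fixed open set of parameters into $G$. Its Jacobian will be $t^D$ times a positive function independent of $t$. With $f_t=e^{it\varphi(L)}\chi(L)f$, we show that
\begin{equation}\label{eq:height}
\lim_{t\to\infty}t^{D/2}\abs{f_t\circ g_t}\text{ exists and is positive on a set of positive measure.}
\end{equation}
Fatou's lemma then gives $\norm{f_t}_p^p\gtrsim t^{D-Dp/2}$ for large $t$, as required.

\emph{The group $\VV_{2n+2}$.} For $x\in\R^n$ put $p_x(s)=\sum_{j<n}(-s)^jx_{n-1-j}/j!$. Define $M_a$ by $p_{M_ax}=p_x(\cdot+a)$, so that $\det M_a=1$, and let
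\[S_a(x)=\tfrac12\jap{B_ax,x}=\tfrac12\int_0^ap_x(s)^2\,ds.\]
Then $\pi(\exp aX)\psi(x)=e^{i\tau a+i\zeta S_a(x)}\psi(M_ax)$. Rescaling $[0,a]$ to $[0,1]$ gives
\begin{equation}\label{eq:B}
\det B_a=c_na^{n^2},\qquad\abs x^2+\abs{M_ax}^2\lesssim a^{-1}\jap{B_ax,x}\qquad(a\ge1),
\end{equation}
with $c_n>0$. Haar measure is Lebesgue measure in the coordinates
\[g=\exp\Big(\sum_{j<n}y_jY_j\Big)\exp\Big(\sum_{j<n}(-1)^{n+j}\ell_jY_{2n-1-j}+zZ\Big)\exp(aX).\]
Fix a nonzero real $f_0\in\Sch(\R^n)$. The matrix coefficient
\[E_{\zeta,\tau}(g)=\jap{\pi_{\zeta,\tau}(g)\psi_{\zeta,\tau},f_0}=e^{i(\tau a+\zeta z)}\int e^{i\zeta(\ell\cdot x+S_a(x))}\psi_{\zeta,\tau}(M_ax)f_0(x-y)\,dx\]
satisfies $LE_{\zeta,\tau}=\lambda E_{\zeta,\tau}$. Put $f=\iint\kappa E_{\zeta,\tau}\,d\zeta\,d\tau$.

The $x$-integral is a Schwartz function of $(y,\ell)$. Its seminorms, also after differentiation in $a,\zeta,\tau$, grow polynomially in $a$, with a degree independent of the number of $\tau$-derivatives. Integration by parts in $\zeta$ and then in $\tau$ shows that $f\in\Sch(G)$, with continuous dependence on $\kappa$. Uniqueness for the Schr\"odinger equation gives $e^{isL}f=\iint\kappa e^{is\lambda}E_{\zeta,\tau}\,d\zeta\,d\tau$. By Fourier inversion,
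\begin{equation}\label{eq:ft}
f_t=\iint e^{it\Phi}\,\kappa\,\chi(\lambda)\,E_{\zeta,\tau}\,d\zeta\,d\tau.
\end{equation}

For $(u,v)\in\mathcal O$ and $x',x''\in\R^n$, define $g_t$ by
\[a=tv,\qquad\ell=-B_ax_c,\qquad y=x_c-x'',\qquad z=tu+S_a(x_c),\]
where $x_c=M_a^{-1}x'$. Its Jacobian is $c_nv^{n^2}t^{n^2+2}$. Completing the square, we get
\[E_{\zeta,\tau}(g_t)=e^{it(\zeta u+\tau v)}\int e^{i\zeta S_a(x)}\psi_{\zeta,\tau}(x'+M_ax)f_0(x''+x)\,dx.\]
By \eqref{eq:gauss}, the last integral is $(2\pi i/\zeta)^{n/2}(\det B_a)^{-1/2}$ times
\[\iint e^{-\frac i{2\zeta}\jap{B_a^{-1}\xi,\xi}}\,\widehat\psi_{\zeta,\tau}(\xi')\widehat f_0(\xi'')\,e^{i(x'\cdot\xi'+x''\cdot\xi'')}\,d\xi'\,d\xi'',\qquad\xi=M_a^\top\xi'+\xi''.\]
By \eqref{eq:B},
\[\jap{B_a^{-1}\xi,\xi}=\sup_{x\ne0}\frac{(\xi\cdot x)^2}{\jap{B_ax,x}}\lesssim a^{-1}(\abs{\xi'}^2+\abs{\xi''}^2).\]
So the double integral converges to $\psi_{\zeta,\tau}(x')f_0(x'')$, locally uniformly with all derivatives in $(\zeta,\tau)$. Applying (P5) to \eqref{eq:ft}, we find that $t^{(n^2+2)/2}\abs{f_t\circ g_t}$ converges to $\abs{\psi_{\xi(u,v)}(x')f_0(x'')}$ times a positive function of $(u,v)$. This is \eqref{eq:height}.

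\emph{The Cartan group.} We use Lemmas \ref{lem:eigen} and \ref{lem:phase} with $n=1$. Put $e_\theta=(\cos\theta,\sin\theta)$, $r=x\cdot e_\theta$ and $a=x\cdot e_\theta^\perp$. Let $q(r,c)=r^2/6+rc/2+c^2/2$, which is a positive definite form. Fix a nonzero $f_0\in C_c^\infty((-\frac12,\frac12))$ and let
\[E_{\zeta,\tau}=\iint e^{i\tau a+i\zeta(e_\theta\cdot w+cz+aq(r,c))}\,\psi_{\zeta,\tau}(r+c)\,f_0(c)f_0(\theta)\,dc\,d\theta.\]
Conjugation by the exponential turns $X_{e_\theta}$ and $X_{e_\theta^\perp}$, on functions of $r$, into $\partial_r$ and $i(\tau+\zeta(r+c)^2/2)$. Thus $LE_{\zeta,\tau}=\lambda E_{\zeta,\tau}$ again. Define $f$ as before. After the integration in $\tau$, the integrand is Schwartz in $x$, and $(\zeta,c,\theta)\mapsto(\zeta c,\zeta e_\theta)$ is a diffeomorphism near its support. Hence $f\in\Sch(G)$, and \eqref{eq:ft} follows as above.

For $(u,v)\in\mathcal O$, $\abs\alpha<\frac12$ and $(s_0,c_0)\in\R^2$, define $g_t$ by
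\[x=tv\,e_\alpha^\perp,\qquad z=-tv\,\partial_2q,\qquad w=t(u+vq)\,e_\alpha-t^2v^2\,\partial_1q\;e_\alpha^\perp,\]
where $q$ and its derivatives are evaluated at $(s_0,c_0)$. The Jacobian is a constant times $v^4t^6$. Substitute $\theta=\alpha+s/(tv)$, so that $r=tv\sin\frac s{tv}$ and $a=tv\cos\frac s{tv}$. The phase becomes
\[t\big(\zeta u+\tau v+\zeta v\,q(s-s_0,c-c_0)\big)+R_t,\]
where $R_t$ and all its derivatives in $(s,c,\zeta,\tau)$ are $O(t^{-1}\jap s^4)$ on the support. There we also have $\abs r\ge\abs s/2$. Therefore
\[e^{iR_t}\psi_{\zeta,\tau}(r+c)f_0(c)f_0(\theta)\longrightarrow\psi_{\zeta,\tau}(s+c)f_0(c)f_0(\alpha)\]
in $\Sch(\R^2_{s,c})$, locally uniformly with all derivatives in $(\zeta,\tau)$. By \eqref{eq:gauss},
\[t^2e^{-it(\zeta u+\tau v)}E_{\zeta,\tau}(g_t)\longrightarrow\frac{C}{\zeta v^2}\,\psi_{\zeta,\tau}(s_0+c_0)f_0(c_0)f_0(\alpha)\]
in $C^\infty$ near $\supp\kappa$, with $C\ne0$. Now (P5) gives \eqref{eq:height} with $D=6$.
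\end{proof}

We turn to the upper bounds. Let $K_0$ be the kernel of $\chi_0(\sqrt L)$, where $\chi_0\in C_c^\infty((\frac14,4))$ equals $1$ on $[\frac12,2]$.

\begin{proposition}\label{prop:upper}
Let $D^+=d$ on $\MM_d$, $D^+=n^2+4n+2$ on $\VV_{2n+2}$, and $D^+=6$ on the Cartan group. If $t\ge1$, $F$ is even and $\supp\widehat F\subset[-t,t]$, then for every $\eps>0$,
\[\norm{F(\sqrt L)K_0}_1\lesssim_\eps t^{D^+/2+\eps}\norm F_2.\]
\end{proposition}

We first fix some conventions and prove two lemmas. We may assume that $\norm F_2=1$, that $\eps$ is small and that $t$ is a large power of two. Let $T$ be a power of two comparable to $t^\eps$. Losses of $T^C$, with $C$ depending only on $G$, are harmless. A quantity is \emph{negligible} if it is $O_N(t^{-N})$ for every $N$. Write
\[U(s)=\cos(s\sqrt L)K_0,\qquad K=F(\sqrt L)K_0=\int_{-t}^t\widehat F(s)U(s)\,ds,\]
and note that $\norm F_\infty\le\norm{\widehat F}_1\lesssim t^{1/2}$. The symbol $U'$ stands for $\partial_sU$ or a component of $\nabla U$. Right-invariant operators commute with $L$, so (P1) gives
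\begin{equation}\label{eq:der}
\sup_s\norm{P\widetilde PU'(s)}_2<\infty
\end{equation}
for all left-invariant $P$ and right-invariant $\widetilde P$.

Let $H$ be the normal subgroup generated by the $Y_j$ in the filiform case, and let $H=\{x=0\}$ in the Cartan case. For $\nu\in\Sch(H)$ put $\nu*f(g)=\int_H\nu(h)f(h^{-1}g)\,dh$. This operation commutes with left-invariant operators. The \emph{symbol} of $\nu$ is $\xi\mapsto\int\nu(h)e^{-i\xi\cdot h}dh$, in exponential coordinates. A \emph{bump adapted to a box} centred at the origin is obtained from a member of a fixed bounded subset of $\Sch(H)$ by the linear map taking the unit cube to the box, with $L^1$ normalization. All our boxes have sides between $t^{-C}$ and $t^C$. By (P1), every polynomially weighted $L^2$ norm of $K$ and of $\nu*K$ is bounded by a power of $t$. By H\"older's inequality, for such functions negligibility in $L^2$ on a set implies negligibility in $L^1$ there.

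\begin{lemma}\label{lem:loc}
Let $\nu$ be a bump, let $\varrho\ge0$ be locally Lipschitz, and let $\Sigma\subset W:=\{\varrho<3t\}$. Suppose that
\begin{enumerate}[(i)]
\item $\abs{\nabla\varrho}\le1$ a.e.\ on $W\setminus\Sigma$ and $\abs{\nabla\varrho}\lesssim t$ a.e.\ on $\Sigma$;
\item $\nu*K_0$ and $\nu*\nabla K_0$ are negligible in $L^2(\{\varrho>t\})$;
\item each $\nu*U'(s)$ is negligible in $L^2(\Sigma)$, uniformly for $\abs s\le t$.
\end{enumerate}
Then $\nu*K$ is negligible in $L^1(G\setminus W)$.
\end{lemma}

\begin{proof}
The function $u=\nu*U$ is even in $s$ and solves $\partial_s^2u+Lu=0$. Put $\mathcal E=\abs{\partial_su}^2+\abs{\nabla u}^2$. Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0\le s\le t$, integration by parts gives
\[\frac d{ds}\int\theta\Big(\frac{\varrho-s}t\Big)\mathcal E\le\frac1t\int\theta'\Big(\frac{\varrho-s}t\Big)(\abs{\nabla\varrho}-1)\,\mathcal E\lesssim\int_\Sigma\mathcal E.\]
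The weight vanishes on $\{\varrho\le t\}$ and equals $1$ outside $W$. So $\partial_su$ is negligible in $L^2(G\setminus W)$. By (ii) and integration in $s$, the same holds for $u$, and hence for $\nu*K$.
\end{proof}

In particular, we may take $\Sigma=\emptyset$ and $\varrho=\max(1,c\abs g)$, where $\abs g$ is a smooth homogeneous norm and $c$ is small. This gives:
\begin{equation}\label{eq:ball}
\parbox{0.85\textwidth}{if the box of $\nu$ lies in $\{\abs g\lesssim t^{1-\delta}\}$ for a fixed $\delta>0$, then $\nu*K$ is negligible outside a ball $\{\abs g\lesssim t\}$, which has measure $O(t^Q)$.}
\end{equation}

\begin{lemma}\label{lem:planch}
Let $G$ be $\MM_d$ or the Cartan group, so that $H$ is abelian. Let $\Omega$ be a centred frequency box with sides parallel to the axes, and let $P_\Omega$ be the left convolution with symbol $\mathbf 1_\Omega$. Then $\norm{P_\Omega K}_2^2\lesssim\abs\Omega$.
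\end{lemma}

\begin{proof}
Let $K_1\in\Sch(G)$ be the kernel of $\chi_1(\sqrt L)$, where $\chi_1\in C_c^\infty((0,\infty))$ equals $1$ on $[\frac18,4]$. For $1\le r\le2$, the function $(F\chi_0)(r\sqrt L)K_1$ is a dilate of $K$. The dual dilation by $r$ enlarges $\Omega$, so
\[\norm{P_\Omega K}_2^2\lesssim\norm{(F\chi_0)(r\sqrt L)P_\Omega K_1}_2^2.\]
We have $\sup_{\lambda>0}\int_1^2\abs{(F\chi_0)(r\lambda)}^2dr\lesssim1$. Averaging in $r$ and using the spectral theorem, we obtain $\norm{P_\Omega K}_2^2\lesssim\norm{P_\Omega K_1}_2^2\lesssim\abs\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Fix an even $\vartheta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. We decompose $\vartheta(\cdot/T)$ into dyadic pieces. The piece of size $b$ is $\vartheta(\cdot/b)-\vartheta(2\,\cdot/b)$, except that the lowest piece is $\vartheta(\cdot/b)$.

In each case below the bumps $\nu$ add up to a bump adapted to a box with sides $O(1/T)$, whose symbol is $1$ near the origin. By Taylor's formula $K_0-\sum\nu*K_0$ is negligible in $L^2$, so $K-\sum\nu*K$ is negligible in $L^2$ and in $L^1$. We suppress negligible errors from now on.

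\emph{Step 1: the Cartan group.} Let $(\beta,\gamma)$ be dual to $(z,w)$. Decompose $\beta$ into dyadic sizes $\beta_0\in[t^{-1},T]$ and $\abs\gamma$ into dyadic sizes $\gamma_0\in[T^5t^{-2},T]$. By Lemma \ref{lem:planch}, the corresponding piece of $K$ has squared $L^2$ norm $O(\beta_0\gamma_0^2)$. For the lowest $\gamma_0$, \eqref{eq:ball} bounds its squared $L^1$ norm by $t^{10}\beta_0\gamma_0^2\le T^Ct^6$.

For the other $\gamma_0$, put $R_0=T^2\min(\beta_0^{-1},\gamma_0^{-1/2})$. Choose $R\in\{R_0,2^{12}R_0\}$ so that $\gamma_0R/\beta_0$ is at least $2^6$ or at most $2^{-6}$. For the lowest $\beta_0$ the first alternative holds. Then $T\le R\le t$. On the support of the symbol, one of the two terms on the left below dominates the other, so
\begin{equation}\label{eq:barrier}
\abs[\big]{\beta r+\tfrac12\abs\gamma r^2}\gtrsim\beta_0R+\gamma_0R^2\ge T\qquad(R/2\le\abs r\le3R).
\end{equation}
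Split the symbol smoothly into $O(t/R)$ sectors in $\gamma$ of aperture $R/(100t)$. For a sector with central direction $e$, the bump $\nu$ is adapted to
\[\abs z\le\beta_0^{-1},\qquad\abs{w\cdot e}\le\gamma_0^{-1},\qquad\abs{w\cdot e^\perp}\le t/(R\gamma_0).\]
Use the measure-preserving coordinates $r=x\cdot e$, $a=x\cdot e^\perp$ and
\[z'=z+ra/2,\qquad w'=w\cdot e+r^2a/6,\qquad w''=w\cdot e^\perp+ra^2/3.\]
In them, $X_e=\partial_r$ and $X_{e^\perp}=\partial_a+r\partial_{z'}+\frac12r^2\partial_{w'}+ra\,\partial_{w''}$. Let $\varrho_0(r)$ be $0$ for $\abs r\le R$, $3t$ for $\abs r\ge2R$, and affine in between. With $J=1+(\gamma_0R^2)^{-1}$, put
\[\varrho=\max\Big\{\varrho_0(r),\ \abs a,\ \frac{\abs{z'}}{2R},\ \frac{\abs{w'}}{2R^2J},\ \frac{\abs{w''}}{6RtJ}\Big\},\qquad\Sigma=W\cap\{\abs r\ge R\}.\]
Condition (i) of Lemma \ref{lem:loc} holds because $\abs r\le2R$ and $\abs a\le3t$ on $W$. Condition (ii) holds because $\varrho\le t$ when $\abs x\le T$ and $(z,w)$ is within distance $T$ of the $T^{1/2}$-dilate of the box.

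To check (iii), take the Fourier transform in $w$ and put $e_\gamma=\gamma/\abs\gamma$ and $r_\gamma=x\cdot e_\gamma$. Then
\[X_{e_\gamma^\perp}-\widetilde X_{e_\gamma^\perp}=r_\gamma\partial_z+\tfrac i2\abs\gamma r_\gamma^2.\]
After the Fourier transform in $z$, this is multiplication by $iV$, where $V=\beta r_\gamma+\frac12\abs\gamma r_\gamma^2$. By \eqref{eq:der}, $V^N$ times the partial Fourier transform of $U'$ is bounded in $L^2$, for every $N$. If $R\le\abs r\le2R$, $\abs a\le3t$ and $\gamma$ lies in the sector, then $R/2\le\abs{r_\gamma}\le3R$. So \eqref{eq:barrier} and Plancherel's theorem give $\norm{\nu*U'}_{L^2(\Sigma)}\lesssim_NT^{-N}$.

We have $\abs W\lesssim t^5R^5J^2$. By the Cauchy--Schwarz inequality and the bounded overlap of the sectors, the squared $L^1$ norm of the whole piece is at most a constant times
\[\frac tR\cdot t^5R^5J^2\cdot\beta_0\gamma_0^2=t^6\beta_0(1+\gamma_0R^2)^2\le T^Ct^6.\]
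There are $O(\log^2t)$ pieces, so the Cartan case is proved.

\emph{Step 2: decomposition on filiform groups.} Let $m$ be the number of the $Y_j$, and put $M=m(m-1)/2$ and $\Lambda=T^m$. We now use the coordinates $g=\exp(\sum y_jY_j+zZ)\exp(aX)$. Identify $\R^m$ with the span of the $Y_j$ and write $[y,v]=\omega(y,v)Z$. On $\MM_d$, set $\omega=0$ and omit $z$ and its dual variable. For $v\in\R^m$ put
\[D_v=v\cdot\nabla_y+\tfrac12\omega(y,v)\partial_z,\qquad\widetilde D_v=v\cdot\nabla_y-\tfrac12\omega(y,v)\partial_z.\]
Then $X=\partial_a$, the left-invariant field $Y_j$ is $D_v$ with $v=e^{a\ad X}Y_j$, and $\widetilde D_v(\nu*f)=(\widetilde D_v\nu)*f$.

Let $(\eta,\zeta)$ be dual to $(y,z)$. Decompose $\zeta$ into dyadic sizes $\zeta_0\in[t^{-m},T]$. For each $\zeta_0$, let $A_*$ be the least dyadic $A\in[T,t]$ with $\zeta_0tA^{m-1}\ge1$. On $\MM_d$ let $A_*=t$. With $\Theta_A(\eta)=\prod_j\vartheta(A^j\eta_j/\Lambda)$, write
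\[\Theta_T=\sum_{T\le A<A_*}(\Theta_A-\Theta_{2A})+\Theta_{A_*}.\]
Each difference is one fixed function of $\eta'=(A^j\eta_j/\Lambda)_j$, compactly supported away from $0$. By compactness, it splits into finitely many parts such that, on the support of each, $\abs{\sum_j\eta_j'a^j/j!}\gtrsim1$ for $a$ in two intervals $I_-\subset[-2,-1]$ and $I_+\subset[1,2]$. Multiply by the cutoff in $\zeta$. We call the bumps coming from these parts \emph{trapped}, and those coming from $\Theta_{A_*}$ \emph{free}, with $A=A_*$. There are $O(\log^2t)$ bumps. Each is adapted to $\abs{y_j}\le A^j/\Lambda$, $\abs z\le\zeta_0^{-1}$, and \eqref{eq:ball} applies to each.

\emph{Step 3: trapped bumps.} We claim that, for a trapped $\nu$, the function $\nu*K$ is negligible outside
\begin{equation}\label{eq:trap}
\{\abs a\le2A,\ \abs{y_j}\le3t(2A)^j\text{ for all }j\}.
\end{equation}
Let $\varrho_0(a)$ vanish between $AI_-$ and $AI_+$, be affine on these intervals, and equal $3t$ beyond them. Put
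\[\varrho=\max\big\{\varrho_0(a),\ \max_j\abs{y_j}(2A)^{-j}\big\},\qquad\Sigma=W\cap\{a\in AI_-\cup AI_+\}.\]
Conditions (i) and (ii) of Lemma \ref{lem:loc} hold because $Y_0y_j=a^j/j!$ and $A\ge T$.

For (iii), fix $a_0\in AI_-\cup AI_+$ and let $v=(a_0^j/j!)_j$. The operators $\mathcal A=v\cdot\nabla_y$ and $\mathcal B=\frac12\omega(y,v)\partial_z$ commute, since $\omega(v,v)=0$. By the choice of $I_\pm$, the function $\Lambda^N\mathcal A^{-N}\nu$ is a bump adapted to the same box as $\nu$. The operator $\mathcal B$ preserves such bumps, since $\zeta_0A^{m-1}\le1$. Thus
\[\nu=(\widetilde D_v+\mathcal B)^N\mathcal A^{-N}\nu=\Lambda^{-N}\sum_{j\le N}\widetilde D_v^j\nu_j\]
with bumps $\nu_j$ adapted to that box. On the slice $\{a=a_0\}$ we have $\widetilde D_v=Y_0-2\mathcal B$, and these two operators commute and are tangent to the slice. On $W$ we have $\abs{\omega(y,v)}\lesssim tA^{m-1}\le\zeta_0^{-1}$. Therefore, on $W\cap\{a=a_0\}$,
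\[\abs{\nu*U'}\lesssim\Lambda^{-N}\sum_{i,j,l\le N}\abs{(\zeta_0^{-l}\partial_z^l\nu_j)*Y_0^iU'},\]
where only $l=0$ occurs on $\MM_d$. Left convolution acts within the slice, and $\norm f_{L^2(a=a_0)}\lesssim\norm f_2+\norm{Xf}_2$. By \eqref{eq:der}, the right side is $O_N(\Lambda^{-N})$ in $L^2$ of the slice. Integrating in $a_0$ proves (iii) and the claim.

On $\MM_d$, Lemma \ref{lem:planch} gives $\norm{\nu*K}_2^2\lesssim T^CA^{-M}$. The set \eqref{eq:trap} has measure $O(t^mA^{M+1})$. So does the ball in \eqref{eq:ball} for the free bump, which has $A=t$. In all cases $\norm{\nu*K}_1^2\lesssim T^Ct^{m+1}=T^Ct^d$, which settles $\MM_d$.

On $\VV_d$, where $m=2n$, Young's inequality on each slice gives
\begin{equation}\label{eq:mass}
\norm{\nu*K}_2^2\le\norm F_\infty^2\norm{\nu*K_0}_2^2\lesssim t\norm\nu_{L^2(H)}^2\lesssim T^Ct\,\zeta_0A^{-M}.
\end{equation}
By \eqref{eq:ball} we may restrict to $\abs z\lesssim t^{m+1}$. For a trapped bump $\zeta_0A\le t^{-1}$, so $\norm{\nu*K}_1^2\lesssim T^Ct^{2m+1}$. For the free bump with the lowest $\zeta_0$ we have $A=t$, and \eqref{eq:ball} gives $\norm{\nu*K}_1^2\lesssim T^Ct^{m+3}$. Both exponents are at most $D^+$.

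\emph{Step 4: the other free bumps on $\VV_d$.} Put $\check\nu(h)=\nu(h^{-1})$ and $f*\check\nu(g)=\int_Hf(gh^{-1})\check\nu(h)\,dh$. Since $K(g^{-1})=K(g)$, we have $K*\check\nu(g)=\nu*K(g^{-1})$. Hence $K$ is the sum of the functions $K'=\nu*K*\check\nu'$ over all pairs of our bumps, and
\[\norm{K'}_1\lesssim\min(\norm{\nu*K}_1,\norm{\nu'*K}_1).\]
It remains to treat pairs of free bumps for which neither size $\zeta_0$ is the lowest. As $Z$ is central, $K'=0$ unless the two values of $\zeta_0$, and hence of $A$, are comparable. The definition of $A_*$ gives
\[t^{-1}\le\zeta_0A^{m-1}\lesssim\Lambda.\]

A right-invariant derivative of $K'$ in the direction $Y_j$ falls on $\nu$, and a left-invariant one falls on $\check\nu'$. Either one produces a bump times $\Lambda A^{-j}$. Likewise, $\partial_z^{-1}$ produces a bump times $\zeta_0^{-1}$. Put $\abs v_A^2=\sum_jA^{-2j}v_j^2$, and let $v=v(a)$ be measurable with
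\begin{equation}\label{eq:v}
\abs v_A\le1,\qquad\abs{e^{-a\ad X}v}_A\le1.
\end{equation}
On each slice, $D_v=\sum_j(e^{-a\ad X}v)_jY_j$ and $D_v-\widetilde D_v=\omega(y,v)\partial_z$. Consequently
\[\norm{\omega(y,v)^NK'}_2=\norm{(D_v-\widetilde D_v)^N\partial_z^{-N}K'}_2\lesssim_N(\Lambda/\zeta_0)^N\norm K_2,\]
so $K'$ is negligible where $\abs{\omega(y,v)}>T\Lambda/\zeta_0$.

On $\R^m$, the map $e^{a\ad X}$ is the image of $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ under an irreducible representation of $SL_2(\R)$. By the singular value decomposition in $SL_2(\R)$, its singular values are comparable to $\jap a^{\pm1},\jap a^{\pm3},\dots,\jap a^{\pm(2n-1)}$. Passing to the norm $\abs\cdot_A$ replaces $a$ by $a/A$. Suitable multiples of singular vectors therefore give $v^1,\dots,v^m$ satisfying \eqref{eq:v}, with
\[\abs{\det(v^1,\dots,v^m)}\gtrsim A^M\jap{a/A}^{-n^2}.\]
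The form $\omega$ is nondegenerate, and by \eqref{eq:ball} the function $K'$ is negligible unless $\abs a\lesssim t$ and $\abs z\lesssim t^{m+1}$. So $K'$ is negligible outside a set of measure $O(T^Ct^{m+2+n^2}\zeta_0^{-m}A^{-M})$. By \eqref{eq:mass},
\[\norm{K'}_1^2\lesssim T^Ct^{n^2+m+3}\,\zeta_0\,(\zeta_0A^{m-1})^{-m}\le T^Ct^{n^2+m+3}(\zeta_0A^{m-1})^{1-m}\le T^Ct^{n^2+4n+2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $F$ be supported in $[\frac12,2]$. Its even extension is a sum of even functions $F_j$, $j\ge0$, with $\supp\widehat F_j\subset[-2^j,2^j]$ and $\norm{F_j}_2\lesssim2^{-js}\norm F_{L^2_s}$. The kernel of $F(\sqrt L)$ is $\sum_jF_j(\sqrt L)K_0$. Proposition \ref{prop:upper}, dilation and a partition of unity give
\begin{equation}\label{eq:L1}
\norm{F(L)}_{L^1\to L^1}\lesssim_{I,s}\norm F_{L^2_s}\qquad(s>D^+/2)
\end{equation}
for $F$ supported in any compact $I\subset(0,\infty)$. By (P4), $\varsigma(L)\le D^+/2$.

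On $\MM_d$ the matching lower bound is in Theorem \ref{thm:known}. On the other groups, the multiplier $e^{it\lambda}\chi(\lambda)$ has $\norm\cdot_{\infty,s}$ norm $O(\jap t^s)$. Theorem \ref{thm:main} with $p\downarrow1$ gives $\varsigma_-(L)\ge D/2$. This proves (b) and (c), and substituting $n=d/2-1$ proves (a).
\end{proof}

\section{Closing remarks}

\begin{remark}
We have not found the exact threshold on $\VV_d$: the bounds in Theorem \ref{thm:intro}(a) differ by $d-2$. Nor do we know whether some stratified groups of dimension $d$ have a threshold larger than $(\frac18+o(1))d^2$. Theorem \ref{thm:known} leaves room for a factor of two.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} has no loss in the exponent, whereas the upper bounds lose $t^\eps$. It remains open whether $\norm{L^{it}}_{L^p\to L^p}$ is comparable to $\jap t^{6\abs{\frac12-\frac1p}}$ on the Cartan group for $1<p<\infty$.
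\end{remark}

\begin{thebibliography}{99}

\bibitem{Bu23} A. Bulj. Generic norm growth of powers of homogeneous unimodular Fourier multipliers. arXiv preprint, August 2023.

\bibitem{Ch91} M. Christ. $L^p$ bounds for spectral multipliers on nilpotent groups. \emph{Trans. Amer. Math. Soc.}, 328:73--81, 1991.

\bibitem{CL22} Y. Colin de Verdi\`ere and C. Letrouit. Propagation of well-prepared states along Martinet singular geodesics. \emph{J. Spectr. Theory}, 12:1235--1253, 2022.

\bibitem{FR16} V. Fischer and M. Ruzhansky. \emph{Quantization on nilpotent Lie groups}. Birkh\"auser, 2016.

\bibitem{Fo75} G. B. Folland. Subelliptic estimates and function spaces on nilpotent Lie groups. \emph{Ark. Mat.}, 13:161--207, 1975.

\bibitem{HY26} Z. Han and Z. Yang. A sharp spectral multiplier theorem on the Engel group. arXiv:2610.08976, 2026.

\bibitem{He93} W. Hebisch. Multiplier theorem on generalized Heisenberg groups. \emph{Colloq. Math.}, 65:231--239, 1993.

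\bibitem{HZ95} W. Hebisch and J. Zienkiewicz. Multiplier theorem on generalized Heisenberg groups II. \emph{Colloq. Math.}, 69:29--36, 1995.

\bibitem{Ho90} L. H\"ormander. \emph{The analysis of linear partial differential operators I}. Springer, second edition, 1990.

\bibitem{Hu84} A. Hulanicki. A functional calculus for Rockland operators on nilpotent Lie groups. \emph{Studia Math.}, 78:253--266, 1984.

\bibitem{Ka76} T. Kato. \emph{Perturbation theory for linear operators}. Springer, second edition, 1976.

\bibitem{Ma12} A. Martini. Analysis of joint spectral multipliers on Lie groups of polynomial growth. \emph{Ann. Inst. Fourier}, 62:1215--1263, 2012.

\bibitem{MM14} A. Martini and D. M\"uller. Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups. \emph{Proc. Lond. Math. Soc.}, 109:1229--1263, 2014.

\bibitem{MM16} A. Martini and D. M\"uller. Spectral multipliers on 2-step groups: topological versus homogeneous dimension. \emph{Geom. Funct. Anal.}, 26:680--702, 2016.

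\bibitem{MM24} A. Martini and D. M\"uller. An FIO-based approach to $L^p$-bounds for the wave equation on 2-step Carnot groups: the case of M\'etivier groups. arXiv:2406.04315, 2024.

\bibitem{MMN23} A. Martini, D. M\"uller and S. Nicolussi Golo. Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type. \emph{J. Eur. Math. Soc.}, 25:785--843, 2023.

\bibitem{MaMe90} G. Mauceri and S. Meda. Vector-valued multipliers on stratified groups. \emph{Rev. Mat. Iberoamericana}, 6:141--154, 1990.

\bibitem{Mo95} R. Montgomery. Hearing the zero locus of a magnetic field. \emph{Comm. Math. Phys.}, 168:651--675, 1995.

\bibitem{MS94} D. M\"uller and E. M. Stein. On spectral multipliers for Heisenberg and related groups. \emph{J. Math. Pures Appl.}, 73:413--440, 1994.

\bibitem{Ni25} L. Niedorf. Spectral multipliers on two-step stratified Lie groups with degenerate group structure. arXiv:2501.16262, 2025.

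\bibitem{Ve70} M. Vergne. Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes. \emph{Bull. Soc. Math. France}, 98:81--116, 1970.

\end{thebibliography}

\end{document}
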